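\documentclass[12pt]{amsart}
\usepackage{url,cite,hyperref,amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\kk}{\mathcal{K}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Spin}{Spin}
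\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\qd}{qd}

\numberwithin{equation}{section}

\title{Arithmetic groups and quasidiagonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the full group C*-algebra of $\SL_n(\Z)$ is not quasidiagonal when $n\geq 6$, and that the same holds for certain cocompact lattices in $\SL_n(\R)$. The reason is an extension principle. For suitable subgroups $\Lambda$ of a lattice $\Gamma$, an irreducible finite dimensional representation of $\Lambda$ that occurs in a representation of $\Gamma$ with small modulus of quasidiagonality must already occur in a finite dimensional representation of $\Gamma$. Spin representations of orthogonal subgroups occur in none. In larger dimensions quasidiagonality fails much more badly. We prove that $C^*(\SL_n(\Z))$ contains a proper isometry when $n\geq 11$, and that it contains the Cuntz algebra $\oo_2$, hence every separable exact C*-algebra, when $n\geq 12$.
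\end{abstract}

\maketitle

\section{Introduction}

A finite set of operators $\Omega$ is quasidiagonal if it almost commutes with arbitrarily large finite rank projections. The modulus $\qd(\Omega)$ of Pimsner, Popa and Voiculescu \cite{PPV} is the error that cannot be avoided (see Definition \ref{def:qd}). For reduced group C*-algebras the qualitative question is closed: by Rosenberg \cite{Hadwin} and Tikuisis, White and Winter \cite{TWW}, $C^*_r(\Gamma)$ is quasidiagonal exactly when $\Gamma$ is amenable. Continuing \cite{CDE}, Eckhardt \cite{Eck16} used the modulus to compare the two classical causes of non-quasidiagonality, a proper isometry and the lack of an amenable trace. He also followed the generators of a free group through the completions $C^*_{\ell^p}(\F_d)$ and showed that their modulus, which is positive for finite $p$, tends to $0$ as $p\to\infty$. His proof rests on Choi's theorem \cite{Choi} that the algebra at the endpoint, the full C*-algebra $C^*(\F_d)$, is residually finite dimensional.

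For other groups this endpoint is poorly understood. A full group C*-algebra always has an amenable trace, namely the trivial character, and for a residually finite group it has many finite dimensional representations as well. Bekka proved that for $\SL_n(\Z)$, $n\geq3$, there are still not enough of them: $C^*(\SL_n(\Z))$ is not residually finite dimensional \cite{Bekka99} and has no faithful trace \cite{Bekka07}. Quasidiagonality is a much softer condition, because it is invariant under homotopy \cite{Voi}. For instance $C^*(\F_2\times\F_2)$ is quasidiagonal \cite[Section 7.4]{BO}, although it is not residually finite dimensional by \cite{Kir93,MIP}. So Bekka's theorems leave a basic question: is $C^*(\SL_n(\Z))$ quasidiagonal?

We know of two earlier ways to show that a full group C*-algebra is not quasidiagonal. The first comes from Kirchberg's work \cite{Kir94} and applies to infinite Kazhdan groups with too few finite dimensional representations, such as simple ones. The second is recent. If a Kazhdan subgroup $\Lambda\subseteq\Gamma$ satisfies $t\Lambda t^{-1}\subsetneq\Lambda$ for some $t\in\Gamma$, then its Kazhdan projection is infinite; see Eckhardt \cite{Eck26}. The first method says nothing about a group as rich in finite quotients as $\SL_n(\Z)$. The second cannot be applied to an arithmetic subgroup $\Lambda\subseteq \SL_n(\Z)$, because $t$ would normalize the group of integer points of the Zariski closure of $\Lambda$ and preserve the index of $\Lambda$ in it. As far as we know, quasidiagonality of $C^*(\Gamma)$ had not been decided for any lattice in a simple real Lie group of rank at least two.

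In Theorems \ref{thm:SL6} and \ref{thm:cocompact} we prove that
\begin{equation*}
C^*(\SL_n(\Z))\textrm{ is not quasidiagonal for }n\geq 6,
\end{equation*}
and that $\SL_n(\R)$ has cocompact lattices with the same property. It follows that no arithmetic subgroup of an almost simple group of $\Q$-rank at least $6$ has a quasidiagonal full C*-algebra. The obstruction comes from subgroups of the following kind.

\begin{definition}\label{def:mobile}
Let $\Gamma$ be a lattice in a connected Lie group $G$. A subgroup $\Lambda\subseteq\Gamma$ is \textbf{mobile} if there are a closed subgroup $L\subseteq G$ containing $\Lambda$ as a lattice, a countable subgroup $M\subseteq L$ that has property (T) as a discrete group, and an element $a\in G$ such that
\begin{enumerate}
\item $a$ commutes with $M$;
\item in every continuous unitary representation of $L$ or of $G$, each $M$-fixed vector is fixed by the whole group;
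\item the images $\mu_j$ of the invariant probability measure on $L/\Lambda$ under the maps $l\Lambda\mapsto a^jl\Gamma$ converge weak*, as $j\to\infty$, to the invariant probability measure $\mu$ on $G/\Gamma$.
\end{enumerate}
\end{definition}

Theorem \ref{thm:main} says that a mobile subgroup cannot tell quasidiagonal representations of $\Gamma$ from finite dimensional ones: the same irreducible finite dimensional representations of $\Lambda$ occur in both. Arithmetic subgroups of $\SO(3,3)$ are mobile in $\SL_6(\Z)$. They have spin representations, and the congruence subgroup property keeps these out of every finite dimensional representation of $\SL_6(\Z)$.

This argument does not produce a proper isometry, and one may ask whether there is one. The second part of the paper answers this in large dimensions by an independent method. In Theorems \ref{thm:isometry} and \ref{thm:O2} we show that $C^*(\SL_n(\Z))$ contains a proper isometry for $n\geq 11$, so that it is not even MF, and that
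\begin{equation*}
\oo_2\hookrightarrow C^*(\SL_n(\Z))\quad\textrm{for }n\geq12.
\end{equation*}
The embedding is of course not unital. By Kirchberg's embedding theorem, every separable exact C*-algebra is then a subalgebra of $C^*(\SL_{12}(\Z))$. The cases $n=3,4,5$ of the original question remain open.

Several ideas below are borrowed. Kazhdan projections entered the study of quasidiagonality with Wassermann \cite{Wass}. They also drive Ozawa's recent proof that the hyperfinite $\mathrm{II}_1$ factor is not quasidiagonal \cite{Ozawa}; see \cite{Moradi} for related work on maximal tensor products. Playing a subgroup against the congruence subgroup property is Bekka's strategy in \cite{Bekka99}, and the failure of that property for groups that are not simply connected goes back to Serre \cite{Serre}. Popa and Vaes \cite{PV} used Kazhdan subgroups of $G$ acting on $G/\Gamma$ to obtain rigidity for infinite measure actions of $\Gamma$. Lemma \ref{lem:tube} is a version of Burger's argument for relative property (T) \cite{Burger}, applied to groups like those studied by Cornulier \cite{Corn}.

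\section{Modulus of quasidiagonality for lattices}

Representations are unitary unless we say otherwise. If $\Lambda\subseteq\Gamma$, an irreducible representation $\sigma$ of $\Lambda$ \textbf{occurs} in a representation $\pi$ of $\Gamma$ if it is contained in $\pi|_\Lambda$.

\begin{definition}[{\cite[Section 5]{PPV}}]\label{def:qd}
The \textbf{modulus of quasidiagonality} of a finite set $\Omega\subseteq B(\hh)$ is
\begin{equation*}
\qd(\Omega)=\sup_{P_0}\,\inf_{P\geq P_0}\,\max_{T\in\Omega}\|[T,P]\|,
\end{equation*}
where $P_0$ and $P$ range over the finite rank projections on $\hh$.
\end{definition}

By Voiculescu's theorem, if a separable unital C*-algebra is quasidiagonal, then each of its finite subsets has modulus $0$ in every faithful unital representation of infinite multiplicity on a separable Hilbert space \cite[Section 7.2]{BO}. We also recall that $C^*(\Gamma_0)\subseteq C^*(\Gamma)$ for any subgroup $\Gamma_0\subseteq \Gamma$, and that $C^*(\Gamma)$ embeds in $M_k(C^*(\Gamma_0))$ when $\Gamma_0$ has finite index $k$. Hence quasidiagonality of the full C*-algebra passes to subgroups and to finite index overgroups.

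\subsection{The obstruction}
Here is the idea of the proof. Suppose a finite rank projection $P$ almost commutes with the generators of $\Gamma$. If $\Lambda$ has property (T), the compression of $P$ to the $\sigma$-isotypic subspace is almost a projection. This information is lost when we conjugate $P$ by one long element of $\Gamma$. It survives, however, if we average over many long elements, chosen according to the position of a random point on the translated orbit $a^jL\Gamma/\Gamma$. The reason is that $M$ acts on all of these orbits by the same elements of $G$. The averaged compressions change little from $j$ to $j+1$, so their norms can never cross from near $1$ to near $0$. On the other hand the orbits eventually fill $G/\Gamma$, and averaging over all of $G/\Gamma$ destroys a finite rank operator unless there are finite dimensional subrepresentations to support it.

\subsection{Setup}
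Fix a mobile subgroup $\Lambda\subseteq\Gamma$, with $L,M,a,\mu_j,\mu$ as in Definition \ref{def:mobile}. We write $dl$ for the invariant probability measure on $L/\Lambda$, and $\|\cdot\|_2$ for the unnormalized Hilbert--Schmidt norm. Since the limit $\mu$ is a probability measure, the sequence $(\mu_j)_{j\geq0}$ is tight, and $\int f\,d\mu_j\to\int f\,d\mu$ for every bounded Borel function $f$ that is continuous $\mu$-almost everywhere.

We need a Borel map $\beta:G\to\Gamma$ with
\begin{equation*}
\beta(g\gamma)=\beta(g)\gamma\qquad(g\in G,\ \gamma\in\Gamma)
\end{equation*}
that takes finitely many values on each compact set and is locally constant off a closed $\Gamma$-invariant null set. To build one, cover $G/\Gamma$ by a locally finite sequence of open sets $U_i$ with null boundary, each the injective image of a relatively compact open set $V_i\subseteq G$. If $i$ is the first index with $g\Gamma\in U_i$, define $\beta(g)$ by $g\in V_i\beta(g)$.

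\begin{definition}\label{def:constants}
By property (T) there are a finite set $S\subseteq M$ and a constant $K\geq1$ such that, in every representation of $M$, the distance from a vector $\xi$ to the fixed vectors is at most $K\max_{s\in S}\|s\xi-\xi\|$. Put $\ve=1/(8K)$. Choose a compact set $C\subseteq G/\Gamma$ with $\mu_j(C)\geq 1-\ve^2$ for all $j\geq0$, and set
\begin{equation*}
\Omega=\{\beta(sg)\beta(g)^{-1}: s\in S\cup\{a\},\ g\Gamma\in C\}\subseteq\Gamma .
\end{equation*}
\end{definition}

The element $\beta(sg)\beta(g)^{-1}$ depends only on $s$ and $g\Gamma$. We may therefore let $g$ range over a compact subset of $G$, which shows that $\Omega$ is finite.

Now let $\pi$ be a representation of $\Gamma$ on a separable Hilbert space $\hh$, and let $\sigma$ be an irreducible representation of $\Lambda$ on a finite dimensional space $V$. Let $\kk$ be the Hilbert space of measurable maps $F:L\to B(V,\hh)$ such that
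\begin{equation*}
F(l\lambda)=\pi(\lambda)^{-1}F(l)\sigma(\lambda)\quad(\lambda\in\Lambda),\qquad \|F\|^2=\int_{L/\Lambda}\|F(l)\|_2^2\,dl<\infty.
\end{equation*}
The group $L$ acts on $\kk$ by left translation. Its fixed vectors are the constant maps, whose values are the intertwiners $T\in\Hom_\Lambda(\sigma,\pi)$. Let $Q$ be the projection onto them. By Definition \ref{def:mobile}(2), $Q$ is also the projection onto the $M$-fixed vectors.

\begin{definition}
Let $P$ be a finite rank projection on $\hh$. For $g\in G$ put
\begin{equation*}
P(g)=\pi(\beta(g))^{-1}P\,\pi(\beta(g)),
\end{equation*}
so that $P(g\gamma)=\pi(\gamma)^{-1}P(g)\pi(\gamma)$ for $\gamma\in\Gamma$. For $j\geq0$ define a projection $E_j$ and a positive contraction $A_j$ on $\kk$ by
\begin{equation*}
(E_jF)(l)=P(a^jl)F(l),\qquad A_j=QE_jQ.
\end{equation*}
\end{definition}

The next two lemmas pull the norms $\|A_j\|$ in opposite directions.

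\begin{lemma}\label{lem:gap}
Suppose $\|[\pi(\gamma),P]\|\leq\ve$ for all $\gamma\in\Omega$. Then for every $j\geq0$,
\begin{equation*}
\|A_j\|\notin[1/4,3/4]\qquad\textrm{and}\qquad\|A_{j+1}-A_j\|\leq 1/4 .
\end{equation*}
\end{lemma}

\begin{proof}
Let $s\in S\cup\{a\}$. We have
\begin{equation*}
\|P(sg)-P(g)\|=\|[\pi(\beta(sg)\beta(g)^{-1}),P]\|.
\end{equation*}
This is at most $\ve$ when $g\Gamma\in C$, and it is always at most $1$. Hence for an intertwiner $T$ with $\|T\|_2=1$,
\begin{equation}\label{eq:step}
\int_{L/\Lambda}\big\|\big(P(sa^jl)-P(a^jl)\big)T\big\|_2^2\,dl\leq\ve^2+1-\mu_j(C)\leq(2\ve)^2 .
\end{equation}
With $s=a$ this says that $\|(E_{j+1}-E_j)Q\|\leq2\ve\leq1/4$, which gives the second assertion.

For $s\in S$ we have $sa^jl=a^jsl$, so \eqref{eq:step} says that $s$ moves the vector $E_jT\in\kk$ by at most $2\ve$. Therefore $\|(1-Q)E_jQ\|\leq2K\ve=1/4$, and
\begin{equation*}
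0\leq A_j-A_j^2=QE_j(1-Q)E_jQ\leq1/16 .
\end{equation*}
Since $t-t^2\geq3/16$ on $[1/4,3/4]$, the spectrum of $A_j$ misses this interval.
\end{proof}

\begin{lemma}\label{lem:decay}
Suppose $\sigma$ occurs in no finite dimensional subrepresentation of $\pi$. Then $\|A_j\|\to0$ for every finite rank projection $P$.
\end{lemma}

\begin{proof}
Let $\hh_0$ be the orthogonal complement of the span of all finite dimensional invariant subspaces of $\hh$, and let $Z$ be the projection onto $\hh_0$. It commutes with $\pi(\Gamma)$, and by hypothesis $ZT=T$ for every intertwiner $T$.

The group $\Gamma$ acts by conjugation on the Hilbert--Schmidt operators on $\hh_0$. This representation has no nonzero fixed vector $x$, since the eigenspaces of $x^*x$ for positive eigenvalues would be finite dimensional and invariant. So the representation of $G$ induced from it has no nonzero $G$-fixed vector, and by Definition \ref{def:mobile}(2) it has no nonzero $M$-fixed vector.

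The map $\Phi_0(g)=ZP(g)Z$ is a vector in this induced representation, with $\|\Phi_0(g)\|_2^2\leq\Tr P$. The element of least norm in the closed convex hull of its $M$-orbit is $M$-fixed, hence zero. Given $\eta>0$ we can thus find a finite convex combination
\begin{equation*}
\Phi(g)=\sum_ic_i\Phi_0(m_ig),\quad m_i\in M,\qquad\textrm{with}\qquad\int_{G/\Gamma}\|\Phi(g)\|_2\,d\mu<\eta .
\end{equation*}

Let $T$ be an intertwiner with $\|T\|_2=1$. The function $l\mapsto\Tr(T^*\Phi_0(a^jl)T)$ is well defined on $L/\Lambda$. Each $m_i$ lies in $L$ and commutes with $a$, so invariance of $dl$ gives
\begin{align*}
\la A_jT,T\ra&=\int_{L/\Lambda}\Tr(T^*\Phi_0(a^jl)T)\,dl\\
&=\int_{L/\Lambda}\Tr(T^*\Phi(a^jl)T)\,dl\ \leq\ \int_{G/\Gamma}\|\Phi(g)\|_2\,d\mu_j .
\end{align*}
The right side does not depend on $T$. Its integrand is bounded and locally constant off a closed null set. Hence $\limsup_j\|A_j\|\leq\eta$.
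\end{proof}

\subsection{Main Theorem}

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a mobile subgroup of a lattice $\Gamma$. There are a finite set $\Omega\subseteq\Gamma$ and $\ve>0$ with the following property. If an irreducible finite dimensional representation $\sigma$ of $\Lambda$ occurs in a separable representation $\pi$ of $\Gamma$ with $\qd(\pi(\Omega))<\ve$, then $\sigma$ occurs in a finite dimensional subrepresentation of $\pi$.

In particular, if $C^*(\Gamma)$ is quasidiagonal, then every irreducible finite dimensional representation of $\Lambda$ occurs in a finite dimensional representation of $\Gamma$.
\end{theorem}

\begin{proof}
Take $\Omega$ and $\ve$ from Definition \ref{def:constants}. Fix an intertwiner $T$ with $\|T\|_2=1$. Choose a finite set $\Omega_0\subseteq\Gamma$ such that $\{l\Lambda:\beta(l)\in\Omega_0\Lambda\}$ has measure at least $1/2$, and let $P_0$ be the projection onto the span of $\pi(\Omega_0)TV$. Since $\qd(\pi(\Omega))<\ve$, there is a finite rank projection $P\geq P_0$ that satisfies the hypothesis of Lemma \ref{lem:gap}.

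The space $TV$ is $\Lambda$-invariant, so $P\pi(\beta(l))T=\pi(\beta(l))T$ whenever $\beta(l)\in\Omega_0\Lambda$. Thus
\begin{equation*}
\|A_0\|\geq\la A_0T,T\ra=\int_{L/\Lambda}\|P\pi(\beta(l))T\|_2^2\,dl\geq1/2 .
\end{equation*}
By Lemma \ref{lem:gap}, the inequality $\|A_j\|\geq1/2$ forces $\|A_j\|>3/4$ and then $\|A_{j+1}\|\geq1/2$. So $\|A_j\|\geq1/2$ for all $j$, and Lemma \ref{lem:decay} shows that $\sigma$ occurs in a finite dimensional subrepresentation of $\pi$.

For the last statement, let $\pi$ be a faithful separable representation of $C^*(\Gamma)$ of infinite multiplicity that contains the representation induced from $\sigma$. Then $\sigma$ occurs in $\pi$, and $\qd(\pi(\Omega))=0$ if $C^*(\Gamma)$ is quasidiagonal.
\end{proof}

\subsection{Spin representations}
Our mobile subgroups come from two classical theorems. The first is due to Howe and Moore \cite{HM}: in a continuous representation of a connected simple Lie group with finite center, a vector fixed by an unbounded subgroup is fixed by the whole group. The second is the equidistribution theorem of Duke, Rudnick and Sarnak \cite{DRS} and Eskin and McMullen \cite[Theorem 1.2]{EM}. Let $\Gamma$ be a lattice in such a group $G$, let $H$ be the fixed group of an involution of $G$, and suppose $H\cap\Gamma$ is a lattice in $H$. Then the translates by $g$ of the invariant probability measure on $H\Gamma/\Gamma$ converge weak* to $\mu$ as $gH$ leaves the compact subsets of $G/H$.

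\begin{lemma}\label{lem:mobile}
Let $q$ be a quadratic form of signature $(3,3)$ on $\R^6$, let $H=\SO(q)$, and let $L$ be the identity component of $H$. Suppose $\Gamma$ is a lattice in $G=\SL_6(\R)$ with $-1\in\Gamma$. Then every lattice $\Lambda$ of $L$ that is contained in $\Gamma$ is mobile.
\end{lemma}

\begin{proof}
Choose $v\in\R^6$ with $q(v)<0$. The identity component of its stabilizer in $L$ is $\SO(3,2)^\circ$, a simple group of real rank two. Let $M$ be a lattice in it. Then $M$ is unbounded and has property (T) \cite[Chapter 1]{BHV}. Let $a\in G$ act as $2^{-5}$ on $v$ and as $2$ on $v^\perp$. Condition (1) of Definition \ref{def:mobile} is clear, and (2) is the Howe--Moore theorem.

The group $H$ is the fixed group of the involution that sends $g$ to the inverse of its $q$-adjoint. It has two components and $-1\notin L$, so $H=L\times\{\pm1\}$. Since $-1\in\Gamma$, the measure $\mu_0$ is the $H$-invariant probability measure on $H\Gamma/\Gamma$. The forms $q\circ a^{-j}$ tend to infinity, so $a^jH$ leaves the compact subsets of $G/H$. This gives (3).
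\end{proof}

\begin{theorem}\label{thm:SL6}
If $n\geq6$, then $C^*(\SL_n(\Z))$ is not quasidiagonal.
\end{theorem}

\begin{proof}
It suffices to treat $\Gamma=\SL_6(\Z)$. Identify $\Z^6$ with $\bigwedge^2\Z^4$. The map $g\mapsto\wedge^2g$ has kernel $\{\pm1\}$ and sends $\SL_4(\R)$ onto $\SO(q)^\circ$, where $q$ is the Pfaffian, a form of signature $(3,3)$. Let
\begin{equation*}
\Lambda=\{\wedge^2\gamma:\gamma\in\SL_4(\Z),\ \gamma\equiv1 \bmod 3\}\subseteq\Gamma.
\end{equation*}
This group is mobile by Lemma \ref{lem:mobile}. The congruence condition excludes $-1$, so $\gamma$ is determined by $\wedge^2\gamma$. Since $\SL_4(\Z)$ maps onto $\SL_4(\Z/m)$ for every $m$, reduction of $\gamma$ modulo $5$ maps $\Lambda$ onto $\SL_4(\Z/5)$. Choose an irreducible representation of this finite group in which the matrix $-1$ acts as $-1$, and let $\sigma$ be its pullback to $\Lambda$.

Let $\pi$ be a finite dimensional representation of $\Gamma$. By the congruence subgroup property it factors through $\SL_6(\Z/N)$ for some $N$ (see \cite{BMS} and \cite[Section 5]{Bekka07}). Write $15N=5^kN'$ with $N'$ prime to $5$, and choose $\gamma\in\SL_4(\Z)$ with
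\begin{equation*}
\gamma\equiv-1\bmod5^k,\qquad\gamma\equiv1\bmod N'.
\end{equation*}
Then $\lambda=\wedge^2\gamma$ belongs to $\Lambda$ and $\lambda\equiv1\bmod N$. Hence $\pi(\lambda)=1$, while $\sigma(\lambda)=-1$. So $\sigma$ does not occur in $\pi$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}
The conclusion is uniform. Let $\Sigma$ be the set of elementary generators of $\SL_6(\Z)$, and let $R$ bound the word length on $\Omega$. Then $\qd(\pi(\Sigma))\geq\ve/R$ for every separable representation $\pi$ in which the above $\sigma$ occurs, no matter what else $\pi$ contains.
\end{remark}

\begin{corollary}
Let $\Gamma$ be an arithmetic subgroup of an almost $\Q$-simple algebraic group $\mathbf G$ of $\Q$-rank at least $6$. Then $C^*(\Gamma)$ is not quasidiagonal.
\end{corollary}

\begin{proof}
By \cite[Th\'eor\`eme 7.2]{BT}, $\mathbf G$ contains a $\Q$-split almost simple subgroup of the same $\Q$-rank. Every connected Dynkin diagram with at least six vertices contains $A_5$, so there is a $\Q$-morphism $\SL_6\to\mathbf G$ with finite kernel. It embeds a torsion-free finite index subgroup of $\SL_6(\Z)$ in $\Gamma$.
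\end{proof}

Neither unipotent elements nor the congruence subgroup property are essential. In the next theorem a compact real place takes over the role of the prime $5$.

\begin{theorem}\label{thm:cocompact}
For every $n\geq6$ there is a cocompact lattice $\Gamma_n\subseteq\SL_n(\R)$ such that $C^*(\Gamma_n)$ is not quasidiagonal.
\end{theorem}

\begin{proof}
Let $\alpha=2^{1/4}$, and let $x\mapsto\bar x$ be the automorphism of $\Q(\alpha)$ with $\bar\alpha=-\alpha$. Put $J_n=\mathrm{diag}(-\sqrt2,-\sqrt2,-\sqrt2,1,\dots,1)$ and
\begin{equation*}
\Gamma_n=\{g\in\SL_n(\Z[\alpha]):\bar g^{\,t}J_ng=J_n\}.
\end{equation*}
The embedding $\alpha\mapsto i\alpha$ turns the bar into complex conjugation and makes $J_n$ positive definite. It therefore defines a homomorphism $\tau$ from $\Gamma_n$ to a copy of $\SU(n)$. This is a standard construction of a cocompact lattice in $\SL_n(\R)$ \cite[Chapter 6]{Morris}. Since $\Gamma_6\subseteq\Gamma_n$, we may assume $n=6$.

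Let $q$ be the quadratic form over $\Q(\sqrt2)$ with matrix $J_6$. It has signature $(3,3)$, its Galois conjugate is definite, and $\SO(q,\Z[\sqrt2])\subseteq\Gamma_6$. Choose a torsion-free arithmetic subgroup of $\Spin(q)$ whose image $\Lambda$ lies in $\SO(q,\Z[\sqrt2])$. It maps isomorphically onto $\Lambda$, which is a lattice in $\SO(q)^\circ$ and so is mobile by Lemma \ref{lem:mobile}. Galois conjugation gives a homomorphism $\tilde\tau:\Lambda\to\Spin(6)=\SU(4)$ that lifts $\tau:\Lambda\to\SO(6)$. By the Borel density theorem, the image under $\tilde\tau$ of any finite index subgroup is Zariski dense, hence dense, in the compact group $\SU(4)$. Let $\sigma$ be the resulting irreducible representation of $\Lambda$ on $\C^4$.

Let $\pi$ be a finite dimensional representation of $\Gamma_6$. By Margulis superrigidity \cite[Chapter VIII, Theorem B]{Margulis}, there are commuting continuous representations $\pi_1$ of $\SL_6(\R)$ and $\pi_2$ of $\SU(6)$, not necessarily unitary, with $\pi(\gamma)=\pi_1(\gamma)\pi_2(\tau(\gamma))$ on a subgroup of finite index. Then $\pi_1$ is bounded on a cocompact lattice, so it is bounded, and hence trivial. By density, any $T\in\Hom_\Lambda(\sigma,\pi)$ intertwines the standard representation of $\SU(4)$ with the pullback of $\pi_2$ along $\SU(4)\to\SO(6)\subseteq\SU(6)$. The matrix $-1\in\SU(4)$ acts as $-1$ in the first and trivially in the second. Hence $T=0$, and Theorem \ref{thm:main} applies.
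\end{proof}

\section{Arithmetic groups, proper isometries and Cuntz algebras}

We saw in the introduction that conjugation in $\SL_n(\Z)$ cannot compress an arithmetic subgroup. We will compress a Euclidean ball instead. The ball sits in an irrational subspace of a torus, and a Kazhdan projection will isolate that subspace from the rest of the torus.

\begin{definition}\label{def:Delta}
Throughout the section let $O=\Z[\sqrt2]$, $\theta=3+2\sqrt2$, and
\begin{equation*}
q=x_1^2+x_2^2+x_3^2-\sqrt2\,(x_4^2+x_5^2),\qquad\Lambda=\SO(q,O).
\end{equation*}
Let $u$ be multiplication by the unit $\theta$ on $O^5$. Identifying $O^5$ with $\Z^{10}$, we regard $\Lambda\times\la u\ra$ as a subgroup of $\SL_{10}(\Z)$. For $r\in\{1,2\}$ set $A=M_{10\times r}(\Z)=(O^5)^r$ and
\begin{equation*}
\Delta_r=\begin{pmatrix}\Lambda\times\la u\ra&A\\0&\SL_r(\Z)\end{pmatrix}\subseteq\SL_{10+r}(\Z).
\end{equation*}
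\end{definition}

The form $q$ has signature $(3,2)$ and its Galois conjugate $q'$ is positive definite. So $\Lambda$ is a lattice in $\SO(3,2)$ and has property (T). Let $p\in C^*(\Lambda)$ be its Kazhdan projection, which in every representation is the projection onto the $\Lambda$-fixed vectors \cite[Section 17.2]{BO}.

\subsection{A commutative subalgebra}
We have $C^*(A)=C(X)$, where $X=W/A^*$ with $W=\Hom(A,\R)$ and $A^*=\Hom(A,\Z)$. The two real embeddings of $O$ give a splitting
\begin{equation*}
W=W_1\oplus W_2,\qquad W_i\cong(\R^5)^r.
\end{equation*}
The group $\Lambda$ acts on each copy of $\R^5$ in $W_1$ through $\SO(q)$, and on each copy in $W_2$ through the compact group $\SO(q')$. The element $u$ acts on $W_2$ as the scalar $\theta$, and $\SL_r(\Z)$ acts by taking integer combinations of the $r$ components. Let $|\cdot|$ be the Euclidean norm on $\R^5$ defined by $q'$. For $w\in W_i$ let $\|w\|$ be the largest norm of a component of $w$. On $W_2$ this norm is $\Lambda$-invariant.

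If $w\in W_2\cap A^*$, then the lattice points $u^{-k}w=\theta^{-k}w$ tend to $0$, so $w=0$. Thus $W_2$ injects into $X$, and we regard it as a $\sigma$-compact subset of $X$. Fix $t>0$. Since $A^*$ is discrete, there is $s_0>0$ such that the compact set $\{w_1+w_2:\|w_1\|\leq s_0,\ \|w_2\|\leq t\}$ also injects into $X$. For $0<s\leq s_0$ consider the punctured tube
\begin{equation*}
N(s)=\{w_1+w_2:0<\|w_1\|\leq s,\ \|w_2\|\leq t\}\subseteq X.
\end{equation*}

\begin{lemma}\label{lem:tube}
We have $\lim_{s\to0}\sup_\nu\nu(N(s))=0$, where $\nu$ ranges over the $\Lambda$-invariant Borel probability measures on $X$.
\end{lemma}

\begin{proof}
By Furstenberg's lemma \cite[Section 3.2]{Zimmer}, an unbounded subgroup of $\SL_5(\R)$ that preserves a probability measure on the projective space $\mathbb P(\R^5)$ has a finite index subgroup that acts reducibly. By the Borel density theorem $\Lambda$ therefore preserves no such measure. It preserves none on $\mathbb P(W_1)$ either, because taking the first nonzero component is an equivariant Borel map $\mathbb P(W_1)\to\mathbb P(\R^5)$.

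Let $S$ be a finite symmetric generating set of $\Lambda$, and let $b\geq2$ bound the operator norms of its elements on $W_1$. Then
\begin{equation*}
N(s/b)\subseteq gN(s)\subseteq N(bs)\qquad(g\in S,\ s\leq s_0/b).
\end{equation*}
If the lemma fails, there are $c>0$ and invariant probability measures $\nu_k$ with $\nu_k(N(b^{-2k}s_0))\geq c$ for all $k\geq1$. The shells $N(bs)\setminus N(s/b)$, for $s=b^{1-2i}s_0$ and $1\leq i\leq k$, are disjoint. So one of them, say the one with $s=s_k$, has $\nu_k$-measure at most $1/k$. Hence
\begin{equation*}
\nu_k(N(s_k))\geq c,\qquad\nu_k\big(gN(s_k)\,\triangle\,N(s_k)\big)\leq1/k\quad(g\in S).
\end{equation*}
Restrict $\nu_k$ to $N(s_k)$, normalize, and push forward along $w_1+w_2\mapsto\R w_1$. We obtain probability measures on $\mathbb P(W_1)$ that are moved by each $g\in S$ by at most $1/(ck)$ in norm. A weak* limit point is $\Lambda$-invariant, which is a contradiction.
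\end{proof}

\begin{proposition}\label{prop:Theta}
Let $D$ be the C*-algebra of $\Lambda$-invariant functions in $C_0(W_2)$. There is an injective *-homomorphism $\Theta:D\to C^*(A\rtimes\Lambda)\subseteq C^*(\Delta_r)$ such that
\begin{equation}\label{eq:cov}
g\,\Theta(\phi)\,g^{-1}=\Theta(\phi\circ g^{-1})\qquad(\phi\in D,\ g\in\la u\ra\times\SL_r(\Z)).
\end{equation}
\end{proposition}

\begin{proof}
We work in the universal representation of $C^*(\Delta_r)$, where the bounded Borel functions on $X$ act by the spectral theorem. Extend each $\phi\in D$ by zero to such a function. The extension is $\Lambda$-invariant, so it commutes with $p$. Hence $\Theta(\phi)=\phi p$ is a *-homomorphism. It satisfies \eqref{eq:cov}, because $\la u\ra\times\SL_r(\Z)$ preserves $W_2$ and commutes with $\Lambda$.

The point is that $\phi p$ belongs to the C*-algebra, although $\phi$ is not continuous on $X$. Multiplying by a radial cutoff, we may assume that $\phi$ is supported in a ball $\{\|w_2\|\leq t\}$. For $s\leq s_0$ the function
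\begin{equation*}
f_s(w_1+w_2)=\max\{0,1-\|w_1\|/s\}\,\phi(w_2)
\end{equation*}
has compact support that injects into $X$, so it defines an element $f_s\in C(X)$. On $X$ we have $|f_s-\phi|\leq\|\phi\|_\infty1_{N(s)}$. The spectral measure of a unit vector in the range of $p$ is a $\Lambda$-invariant probability measure. Therefore
\begin{equation*}
\|f_sp-\phi p\|^2\leq\|\phi\|_\infty^2\,\sup_\nu\nu(N(s)),
\end{equation*}
which tends to $0$ by Lemma \ref{lem:tube}. So $\Theta(\phi)=\lim_{s\to0}f_sp\in C^*(A\rtimes\Lambda)$.

To see that $\Theta$ is injective, let $\nu$ be Lebesgue measure on a ball $\{\|w_2\|\leq R\}\subseteq W_2$, viewed as a finite $\Lambda$-invariant measure on $X$. In the natural representation of $A\rtimes\Lambda$ on $L^2(X,\nu)$, the constant function $1$ is $\Lambda$-fixed and $f_sp\,1=\phi$. By continuity $\Theta(\phi)1=\phi$ for all $\phi\in D$. If $\phi\neq0$, this vector is nonzero for large $R$.
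\end{proof}

\subsection{Isometries}
The dilation $u^{-1}$ pushes a ball of $W_2$ strictly inside itself. This produces a scaling element in the sense of Blackadar and Cuntz \cite{BC}, and their construction turns it into an isometry.

\begin{theorem}\label{thm:isometry}
If $n\geq11$, then $C^*(\SL_n(\Z))$ contains a proper isometry. In particular it is neither finite nor MF.
\end{theorem}

\begin{proof}
It suffices to find one in $C^*(\Delta_1)$. Let $\phi\in D$ be a radial function with $0\leq\phi\leq1$ that equals $1$ for $\|w\|\leq1$ and $0$ for $\|w\|\geq2$. Put $\psi(w)=\phi(\theta w)$. Since $\theta>2$, we have $\phi\psi=\psi$ and $\phi\neq\psi$. Set
\begin{equation*}
x=u^{-1}\Theta(\phi)^{1/2},\qquad y=(1-\Theta(\phi))^{1/2},\qquad v=x+y.
\end{equation*}
Then $x^*x=\Theta(\phi)$, and $xx^*=\Theta(\psi)$ by \eqref{eq:cov}. Thus $yxx^*y=0$, so $yx=0$ and $v^*v=x^*x+y^2=1$.

The quotient map $\Delta_1\to\la u\ra\cong\Z$ gives a dual action of $\T$ on $C^*(\Delta_1)$ that fixes the range of $\Theta$. Averaging $vv^*=xx^*+y^2+xy+yx^*$ over this action removes the last two terms and leaves $1-\Theta(\phi-\psi)$. This is not $1$, because $\Theta$ is injective. Hence $vv^*\neq1$.
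\end{proof}

\begin{remark}
By \cite[Proposition 2.2]{Eck16}, the element $v$ has the largest possible modulus, $\qd(\{v\})=1$, in every faithful unital representation of $C^*(\SL_n(\Z))$. Its image in the regular representation and in each finite dimensional representation is unitary.
\end{remark}

With one more dimension, the shears in $\SL_2(\Z)$ let us fit arbitrarily many copies of one annulus into another. We write $\precsim$ for Cuntz subequivalence of positive elements, and $h^{\oplus m}$ for the direct sum of $m$ copies of $h$. On projections, $\precsim$ is Murray--von Neumann subequivalence.

\begin{lemma}\label{lem:shear}
Let $r=2$. Let $h,h'\in D_+$ be radial functions that are nonzero exactly on $\{1<\|w\|<8\}$ and on $\{1/4<\|w\|<96\}$, respectively. Then $\Theta(h)^{\oplus m}\precsim\Theta(h')$ over $C^*(\Delta_2)$ for every $m\geq1$.
\end{lemma}

\begin{proof}
Write points of $W_2$ as $w=(x,y)$ with $x,y\in\R^5$. Using a partition of unity in the variable $|y|/|x|\in[0,\infty]$, write $h=h_1+h_2$ with $h_i\in D_+$, where $h_1$ is supported in the cone $\{|y|\leq2|x|\}$ and $h_2$ in the cone $\{|x|\leq2|y|\}$. The element $(x,y)\mapsto(y,-x)$ of $\SL_2(\Z)$ preserves $\|\cdot\|$ and carries the second cone onto the first.

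Let $k$ be a positive multiple of $5$. The shear $g_k(x,y)=(x,y+kx)$ carries the nonzero points of the first cone into
\begin{equation*}
C_k=\{(x,y)\neq0:(k-2)|x|\leq|y|\leq(k+2)|x|\},
\end{equation*}
and the sets $C_k$ are pairwise disjoint. On the first cone $\|w\|/2\leq|x|\leq\|w\|$, so
\begin{equation*}
k\|w\|/4\leq\|g_kw\|\leq2k\|w\|.
\end{equation*}
Choose $i$ with $1\leq k\theta^{-i}<\theta$. Since $\theta<6$, the element $u^{-i}g_k$ multiplies norms on the first cone by factors in $[1/4,12]$.

Thus for each such $k$, both $h_1$ and $h_2$ have translates under $\la u\ra\times\SL_2(\Z)$ that vanish outside $C_k\cap\{h'>0\}$. Using $2m$ different values of $k$, we obtain $m$ translates of $h_1$ and $m$ translates of $h_2$, all pairwise orthogonal. Their sum $f$ vanishes wherever $h'$ does, so $f\precsim h'$ in the commutative algebra $D$. By \eqref{eq:cov},
\begin{equation*}
\Theta(h)^{\oplus m}\precsim\Theta(h_1)^{\oplus m}\oplus\Theta(h_2)^{\oplus m}\precsim\Theta(f)\precsim\Theta(h').\qedhere
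\end{equation*}
\end{proof}

\begin{theorem}\label{thm:O2}
If $n\geq12$, then $C^*(\SL_n(\Z))$ contains a nonzero properly infinite projection. Consequently $\oo_2$, and every other separable exact C*-algebra, embeds in $C^*(\SL_n(\Z))$.
\end{theorem}

\begin{proof}
Identify $C_0(0,\infty)$ with the radial functions in $D$ that vanish at the origin. By \eqref{eq:cov}, $\Theta$ extends from these functions to a *-homomorphism
\begin{equation*}
\Psi:B=C_0(0,\infty)\rtimes\Z\longrightarrow C^*(\Delta_2),
\end{equation*}
where $\Z$ acts by multiplication by $\theta$. The logarithm identifies this action with the translation action of $\Z$ on $\R$, so $B\cong C(\T)\otimes K(\ell^2\Z)$. In particular $B$ has an approximate unit of projections.

Let $h,h'$ be as in Lemma \ref{lem:shear}, and choose a positive contraction $h''\in C_0(0,\infty)$ with $h''h'=h'$. Take a projection $e\in B$ with $\|eh''e-h''\|<1/2$. Then
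\begin{equation*}
h'\precsim(h''-1/2)_+\precsim e.
\end{equation*}
Since $\Theta(h')\neq0$, this shows that $\Psi(e)\neq0$. As $\theta<8$, every $\Z$-orbit in $(0,\infty)$ meets $(1,8)$. So $h$ is full in $B$, and $e\precsim h^{\oplus m}$ for some $m$. Lemma \ref{lem:shear} now gives
\begin{equation*}
\Psi(e)\oplus\Psi(e)\precsim\Theta(h)^{\oplus2m}\precsim\Theta(h')\precsim\Psi(e).
\end{equation*}
Thus $\Psi(e)$ is properly infinite. Its corner contains $\oo_\infty$ and hence a copy of $\oo_2$ \cite[Section 4.2]{Rordam}. Finally, every separable exact C*-algebra embeds in $\oo_2$ by \cite{KP}.
\end{proof}

\begin{remark}
In particular $C^*_r(\F_2)$ embeds in $C^*(\SL_{12}(\Z))$. So both of the obstructions compared in \cite{Eck16} can be found inside this one full group C*-algebra.
\end{remark}

Our methods need room for a Kazhdan subgroup with an unbounded centralizer, and they leave the small dimensions untouched.

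\begin{question}
Is $C^*(\SL_n(\Z))$ quasidiagonal for $n=3,4,5$? For $n=5$ there are spin representations of arithmetic subgroups of $\SO(3,2)$, but we do not know whether they can occur in a quasidiagonal representation of $\SL_5(\Z)$.

We also do not know whether $C^*(\SL_n(\Z))$ is stably finite for $6\leq n\leq10$, or whether the algebras $C^*(\Gamma_n)$ of Theorem \ref{thm:cocompact} are. Could it be that no infinite group with property (T) has a quasidiagonal full C*-algebra?
\end{question}

\end{document}
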